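\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\Ord}{\operatorname{Ord}}

\title{On closures and components of global semianalytic sets}
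\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A subset of a real analytic manifold is global semianalytic
  if it is described by the signs of finitely many analytic functions
  defined on the whole manifold.
  We prove that the closure of such a set,
  and any union of its connected components, is again global semianalytic.
  Both statements were known for relatively compact sets and on surfaces.
  We also show that the number of functions needed
  is bounded in terms of the dimension,
  and that finite covers by open global semianalytic sets
  compute Betti cohomology with finite coefficients.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{manifold} is a real analytic manifold
that is Hausdorff, second countable, and of pure dimension.
A subset of a manifold~$M$ is \emph{basic open}
if it has the form $\{g_1>0,\dots,g_r>0\}$
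with $g_1,\dots,g_r$ analytic on all of~$M$.
It is \emph{global semianalytic}
if it is a finite Boolean combination of basic open sets,
and \emph{C-analytic} if it is the zero set of an analytic function on~$M$.

\subsection{Results}

Semialgebraic sets and semianalytic sets are stable
under taking closures and connected components.
For global semianalytic sets,
this was established in two situations \cite{Rui88,Rui90,AC96};
see also \cite[Chapter~VIII]{ABR96}:

\begin{theorem}[Ruiz, Andradas--Castilla]
  Let $X\subset M$ be global semianalytic.
  If $X$ is relatively compact or $\dim M\leq2$,
  then the closure and the connected components of~$X$
  are global semianalytic.
\end{theorem}

Further results were obtained
by Acquistapace--Broglia--Shiota~\cite{ABS05},
who proved that an open global semianalytic set
is a finite union of basic open sets.
The general case has remained open.
This led Acquistapace--Broglia--Fernando~\cite{ABF16}
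to introduce the larger class of C-semianalytic sets,
in which locally finite unions are allowed;
see~\cite{ABF22} for an account.
We settle the problem in every dimension:

\begin{Theorem}\label{main}
  Let $X$ be a global semianalytic subset of a manifold.
  Then the closure of~$X$, the interior of~$X$,
  and every union of connected components of~$X$
  are global semianalytic.
\end{Theorem}

This comes with a topological description of these sets
and a bound on their complexity:

\begin{Theorem}\label{char}
  A subset $X$ of an $n$-dimensional manifold~$M$
  is global semianalytic if and only if there is a filtration
  $\emptyset=Z_0\subset\dots\subset Z_k=M$ by C-analytic subsets
  such that $X$ meets each $Z_i\setminus Z_{i-1}$
  in a subset that is both open and closed there.
  In that case, $X$ is described by the signs of
  at most $N$ analytic functions, where $N$ depends only on~$n$.
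\end{Theorem}

The statement about components is the degree-zero case
of a comparison of cohomology.
Let $X\subset M$ be a finite union of basic open sets.
We write $X_{\gl}$ for the site
whose objects are the finite unions of basic open sets contained in~$X$
and whose covers are the finite ones.

\begin{Theorem}\label{coh}
  For every such~$X$ and every finite abelian group~$\Lambda$, the map
  \[
    H^*(X_{\gl};\Lambda)\to H^*(X;\Lambda)
  \]
  is an isomorphism.
\end{Theorem}

The semialgebraic counterpart of Theorem~\ref{coh}
is due to Delfs~\cite{Del85}.

\subsection{Strategy}

Our proof of Theorem~\ref{coh} resembles the way in which Aoki~\cite{Aok24,Aok26}
compares algebraic invariants of the nonnoetherian ring
of continuous functions on a compact space with Betti cohomology.
He uses geometry of finite type to kill classes
on covers built from finite filtrations by closed subsets.
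A going-down lemma then propagates an isomorphism
from one degree to all higher cohomological degrees.
Killing classes on covers is also the basis
of Benoist's comparison theorem for Stein algebras~\cite{Ben26}.

Here the invariant is the collection of sign conditions
on a ring of analytic functions.
Let $A=A_m$ be the ring of entire functions on~$\CC^m$
that are real on~$\RR^m$.
We call a cohomology class \emph{constant}
if it is pulled back from a point;
in positive degrees this means that it vanishes.
We prove the following two statements by a joint induction:

\begin{Theorem}\label{entire}
  Let $Z\subset\CC^m$ be a closed complex analytic subset
  stable under conjugation, and let $h\in A$.
  Every open and closed subset of $(Z\cap\RR^m)\setminus\{h=0\}$
  is described in~$\RR^m$ by the signs of at most $N$ elements of~$A$,
  where $N$ depends only on~$m$.
\end{Theorem}

\begin{Theorem}\label{cover}
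  Let $h\in A$, let $\Lambda$ be a finite abelian group,
  and let $\xi\in H^q(\RR^m\setminus\{h=0\};\Lambda)$.
  Then $\RR^m\setminus\{h=0\}$ is a finite union of basic open sets,
  defined by elements of~$A$, on each of which $\xi$ is constant.
\end{Theorem}

The covers are constructed along a finite filtration by analytic subsets.
Near a generic point of a stratum,
we replace $h$ by a Taylor polynomial in the normal directions,
which makes the problem semialgebraic.
A stratum may have infinitely many irreducible components,
and the degrees of these polynomials are then unbounded.
A theorem of Br\"ocker bounds the \emph{number} of inequalities needed
regardless of their degrees,
and this lets us add up the descriptions over all components.
The use of orderings in this problem goes back to Ruiz,
and convergent series with one term for each component
appear in~\cite{ABFR10}.
Unlike in~\cite{Aok26},
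the initial degree requires as much work as the others.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{char}]
  Finitely many analytic functions on~$M$
  extend to a Stein complexification~$S$
  with an antiholomorphic involution~$\sigma$
  whose fixed locus is~$M$~\cite{Gra58}.
  Choose a closed embedding $\iota\colon S\to\CC^{2n+1}$
  and put $\iota^*=\overline{\iota\circ\sigma}$.
  Then $(\iota+\iota^*,\sqrt{-1}\,(\iota-\iota^*))$
  is an equivariant closed embedding into~$\CC^m$ with $m=4n+2$.
  Hence we may assume that $M=S\cap\RR^m$
  and that the given functions are restrictions of elements of~$A$.
  The ``if'' part of Theorem~\ref{char}
  now follows by applying Theorem~\ref{entire} to each step of the filtration.

  Let $X$ be described by $g_1,\dots,g_r\in A$.
  By \cite[Theorem~19.2]{Whi65},
  there is a filtration
  $S=S_n\supset\dots\supset S_{-1}=\emptyset$ by analytic subsets
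  whose differences are smooth, satisfy Whitney's condition~(b),
  and are such that each $g_k$ vanishes either identically or nowhere
  on each of their components.
  The construction removes a smaller analytic set at each step.
  By adding its conjugate, we make the $S_i$ stable under conjugation.
  The real parts of the differences are then manifolds
  whose tangent spaces are real forms of the complex ones,
  so they form a Whitney stratification of~$M$.
  The connected components of its strata
  are locally finite and satisfy the frontier condition
  \cite[Chapter~II, Section~5]{GWPL76}.

  The set~$X$ is a union of such components.
  Therefore so are its closure, its interior,
  and every union of its connected components.
  Each $S_i\cap\RR^m$ is the real zero set of one element of~$A$.
  Applying Theorem~\ref{entire} to the $n+1$ strata
  proves the remaining assertions.
\end{proof}

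We prove Theorems~\ref{entire}, \ref{cover}, and~\ref{coh}
in Section~\ref{s:proof}.
We make no attempt to optimize~$N$.

\subsection*{Convention}

Cohomology of spaces is singular cohomology.
For a finite tuple~$\ba$ in~$A$,
we write $|\ba|$ for its Euclidean norm, a function on~$\RR^m$.
We write $\dim\ba$ for the dimension of its zero set in~$\CC^m$,
which is $-1$ if that set is empty.
Every continuous function on~$\RR^m$ is dominated
by a power series in $x_1^2+\dots+x_m^2$ that lies in~$A$.
The letter~$w$ denotes a sufficiently large positive element of~$A$,
which may change from line to line.
In a series $\sum_j\epsilon_jg_j$,
the $\epsilon_j$ are positive constants
small enough for locally uniform convergence on~$\CC^m$.

\section{Preparation}

Sections~\ref{ss:entire} and~\ref{ss:horns} are analytic.
Section~\ref{ss:ord} concerns orderings of fields,
and Section~\ref{ss:down} recalls the going-down lemma.

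\subsection{Entire functions}\label{ss:entire}

We use Cartan's Theorems~A and~B freely,
together with the fact that the global sections of a coherent ideal sheaf
form a closed subspace of~$\OO(\CC^m)$; see~\cite{GR79}.
Every analytic subset stable under conjugation
is the zero set of finitely many elements of~$A$.
By Scheinberg's form of Carleman approximation~\cite{Sch76},
for two disjoint closed subsets of~$\RR^m$
there is an element of~$A$ that is positive on one and negative on the other.

A \emph{closed prime} is the ideal $\pp\subset A$
of functions vanishing on an irreducible analytic set $Y\subset\CC^m$.
Its zero set is $Z(\pp)=Y\cup\overline Y$, and we put $\dim\pp=\dim Y$.
We write $\kappa(\pp)$ for the fraction field of~$A/\pp$.
For $u\in A\setminus\pp$, we put
\[
  Z_u=\{y\in Z(\pp)\cap\RR^m\mid u(y)\neq0\}.
\]
A statement holds \emph{generically} if it holds on some~$Z_u$.

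We call $\pp$ \emph{invariant} if $Y=\overline Y$.
If it is not, take an entire function $f_1+\sqrt{-1}f_2$,
with $f_1,f_2\in A$, that vanishes on~$Y$ but not on~$\overline Y$.
Then
\begin{equation}\label{e:nonreal}
  f_1^2+f_2^2\in\pp,\qquad f_1\notin\pp.
\end{equation}
In that case $-1$ is a square in~$\kappa(\pp)$, and $Z_{f_1}$ is empty.

The \emph{top primes} of a tuple~$\ba$
are the closed primes of dimension $\dim\ba$ that contain~$\ba$.
There are countably many, and their zero sets form a locally finite family.

\begin{lemma}\label{series}
  Let $\qq_1,\qq_2,\dots$ be the top primes of~$\ba$,
  and let $k_1,k_2,\dots$ be positive integers.
  \begin{enumerate}
    \item The maximal ideal of $A_{\qq_j}$ is finitely generated,
      and some power of it lies in $(\ba)A_{\qq_j}$.
    \item There are $v_j\in A\setminus\qq_j$ such that, for every~$i$,
      each convergent series $\sum_{j\neq i}v_jg_j$ with $g_j\in A$
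      lies in $\qq_i^{k_i}A_{\qq_i}$.
    \item Let $\mathfrak c\subset A$ be a finitely generated ideal
      and suppose that $g\in A$ lies in $\mathfrak cA_{\qq_j}$ for all~$j$.
      Then $ug\in\mathfrak c$ for some $u\in A$ outside every~$\qq_j$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\II$ be a coherent ideal sheaf stable under conjugation,
  and suppose that $\II_z\subset\mathfrak c\OO_z$ at a point~$z$.
  Cartan's theorems, applied to the conductor $(\mathfrak c\OO:\II)$,
  give $u\in A$ with $u(z)\neq0$ such that
  \begin{equation}\label{e:conductor}
    u\cdot(\Gamma(\II)\cap A)\subset\mathfrak c.
  \end{equation}
  Let $\II_j$ be the ideal sheaf of~$Z(\qq_j)$.
  We apply this to the powers of~$\II_j$
  at a point of $Z(\qq_j)$ on no other component of the zero set of~$\ba$.
  Together with R\"uckert's Nullstellensatz, this gives~(1).
  It also shows that $\Gamma(\II_j^k)\cap A\subset\qq_j^kA_{\qq_j}$.

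  For~(2), take for $v_j$ a real section
  of the locally finite product $\prod_{i\neq j}\II_i^{k_i}$
  that is not in~$\qq_j$,
  and use that $\Gamma(\II_i^{k_i})$ is closed.
  For~(3), choose $u_j\notin\qq_j$ with $u_jg\in\mathfrak c$
  and put $u=\sum_j\epsilon_jv_ju_j$.
  Then $ug\in\mathfrak c$ because $\mathfrak c$ is closed.
\end{proof}

\subsection{Horns}\label{ss:horns}

A \emph{horn} at a closed prime~$\pp$
is an open subset of~$\RR^m$ of the form $\{|\bff|<|u|\}$,
where $\bff$ is a tuple in~$\pp$ and $u\in A\setminus\pp$.
Any two horns contain a third,
as one sees by concatenating the tuples and using $uu'e^{-w}$.
A statement holds \emph{near~$\pp$} if it holds on some horn.
By~\eqref{e:nonreal}, a prime that is not invariant has an empty horn.

\begin{lemma}\label{cofinal}
  If $\pp$ is a top prime of~$\ba$,
  then every horn at~$\pp$ contains one of the form $\{|\ba|<|u'|\}$.
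\end{lemma}

\begin{proof}
  Consider the horn $\{|\bff|<|u|\}$.
  Lemma~\ref{series}\,(1) gives $u_0\notin\pp$ and $l\geq1$
  with $|u_0|\,|\bff|^l\leq w|\ba|$.
  Take $u'=u_0u^le^{-w}$.
\end{proof}

Now let $\pp$ be invariant of dimension~$d$,
and put $Z=Z(\pp)$, $\kappa=\kappa(\pp)$, and $c=m-d$.
Choose $F=(F_1,\dots,F_c)$ in~$\pp$
generating the ideal of~$Z$ at a smooth point.
After permuting the coordinates,
the Jacobian determinant of $(x_1,\dots,x_d,F)$ is not in~$\pp$.
By~\eqref{e:conductor},
it has a multiple $\Delta\in A\setminus\pp$ with $\Delta\pp\subset(F)$.
In particular, $Z=\{F=0\}$ away from $\{\Delta=0\}$.

Let $D_1,\dots,D_c$ be the vector fields $\partial/\partial F_i$
in the coordinates $(x_1,\dots,x_d,F)$.
They commute, and their coefficients lie in $\Delta^{-1}A$.
The Taylor map
\[
  T\colon A_{\pp}\to\kappa[[s_1,\dots,s_c]],\qquad
  g\mapsto\sum_{\gamma}(D^{\gamma}g\bmod\pp)\,\frac{s^{\gamma}}{\gamma!},
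\]
is a ring homomorphism that sends $F_i$ to~$s_i$.
It therefore identifies $A_{\pp}/\pp^{k+1}A_{\pp}$ with $\kappa[s]/(s)^{k+1}$.
We write $T_kg$ for the part of $Tg$ of degree at most~$k$,
and regard it as a function of $(y,s)$ for generic $y\in Z\cap\RR^m$.

A \emph{tube} is a set $\{(y,s)\in Z_u\times\RR^c\mid|s|<u(y)^2\}$,
where $u\notin\pp$ is a multiple of~$\Delta$.
Any two tubes contain a third.
Let $\Phi(y,s)$ be the time-one flow of $D_s=\sum_is_iD_i$ starting at~$y$,
so that $F(\Phi(y,s))=s$.
The next lemma is a form of Tougeron's implicit function theorem.

\begin{lemma}\label{tube}
  The map $\Phi$ is defined and continuous on some tube.
  Moreover:
  \begin{enumerate}
    \item For every such tube, there are a horn
      and a continuous map $\Psi=(\pi,F)$ from the horn to the tube
      such that $\Phi\circ\Psi$ is the identity
      and $\pi$ fixes the points of~$Z$.
    \item For $g\in A\setminus\pp$,
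      the functions $g$ and $g\circ\pi$ have the same sign near~$\pp$.
    \item For $g\in A_{\pp}$ and $k\geq0$,
      we have $|g\circ\Phi-T_kg|\leq|s|^k$ on some tube.
    \item If $\pp$ is a top prime of~$\ba$,
      then $|\ba|\geq|F|^l$ near~$\pp$ for some~$l$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fix a multiple $u\notin\pp$ of~$\Delta$.
  On the unit ball around $x\in\RR^m$,
  the functions $u$, $u/\Delta$, $\nabla u$, and $\Delta D_s/|s|$
  are bounded by~$w(x)$, for a suitable $w\geq1$.
  As long as a flow line of~$D_s$ through~$x$ stays in this ball
  and satisfies $|u|\geq|u(x)|/2$,
  its speed is at most $2w(x)^2|s|/|u(x)|$.
  Hence, if
  \[
    |s|<\frac{u(x)^2}{4w(x)^3},
  \]
  the flow line exists for times in $[-1,1]$ and stays in the ball,
  and $u$ changes along it by less than $|u(x)|/2$.

  Taking $x\in Z_u$ gives the first assertion.
  For~(1), take $x$ in the horn $\{|F|<u^2e^{-w}\}$
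  and flow backward with $s=F(x)$.
  The endpoint $\pi(x)$ satisfies $F=0$ and $|u|>|u(x)|/2$,
  so $(\pi(x),F(x))$ lies in the tube defined by~$u$.
  For~(2), take $u$ divisible by~$g$;
  then $g$ has no zero on the flow line.

  For~(3), take $u$ divisible by a denominator of~$g$.
  The derivatives $D^{\gamma}g$ of order $k+1$ lie in $A[1/u]$.
  By Taylor's formula, the error is at most $w(y)|u(y)|^{-K}|s|^{k+1}$
  for some~$K$, and we shrink the tube.
  In particular, each element of $\pp A_{\pp}$
  is bounded by any given positive constant near~$\pp$.
  This gives~(4), since $F_i^l\in\pp\cdot(\ba)A_{\pp}$ for large~$l$.
\end{proof}

\subsection{Orderings}\label{ss:ord}

Let $\kappa$ be a field and $Q\subset\kappa$ a subset.
We write $\Ord(\kappa,Q)$ for the profinite space of orderings
in which every element of~$Q$ is nonnegative,
and $\kappa_{\alpha}$ for the real closure at an ordering~$\alpha$.
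We say that $(\kappa,Q)$ has \emph{width at most~$\rho$} if
$|\Gamma/2\Gamma|\leq2^{\rho}$
for the value group~$\Gamma$ of every valuation
whose ring is convex for some ordering in $\Ord(\kappa,Q)$.

\begin{theorem}[Br\"ocker]\label{broecker}
  For every~$\rho$ there is an integer~$t$ with the following property.
  If $(\kappa,Q)$ has width at most~$\rho$,
  then every open and closed subset of $\Ord(\kappa,Q)$ has the form
  \[
    \bigcup_{a\leq t}\bigcap_{b\leq t}\{G_{ab}>0\},
    \qquad G_{ab}\in\kappa^{\times}.
  \]
\end{theorem}

Indeed, by the trivialization theorem~\cite{Bro76},
a fan in $\Ord(\kappa,Q)$ has at most $2^{\rho+1}$ elements.
So this space of orderings has stability index at most $\rho+1$,
and its $t$-invariant is bounded in terms of the stability index~\cite{Bro84}.
See \cite[Sections~IV.7 and~VI.1]{ABR96}.

If $L/\kappa$ has transcendence degree at most~$c$,
then $(L,Q)$ has width at most $\rho+c$.
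To see this, note that the quotient of the two value groups
has rational rank at most~$c$.
If $\Gamma\subset\Gamma'$ are torsion-free
and $\Gamma'/\Gamma$ is finitely generated of rank~$c'$,
then $|\Gamma'/2\Gamma'|=2^{c'}|\Gamma/2\Gamma|$ by the snake lemma,
and we pass to the colimit.

A \emph{lattice function of size~$t$}
is an expression $\max_{a\leq t}\min_{b\leq t}G_{ab}$.
We call the $G_{ab}$ its entries.
The sum of lattice functions of sizes $t$ and~$t'$ has size~$tt'$.
A \emph{definable set} is given by a formula of ordered rings
in variables $s_1,\dots,s_c$ with parameters in~$\kappa$.
Assertions about it are meant in $\kappa_{\alpha}^c$
for every $\alpha\in\Ord(\kappa,Q)$.

\begin{lemma}\label{separate}
  Suppose that $(\kappa,Q)$ has width at most~$\rho$.
  Let $K_+$ and~$K_-$ be disjoint closed definable subsets
  of the punctured ball $\{0<|s|\leq1\}$.
  Then there are an integer~$k$
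  and a lattice function~$f$ with entries in $\kappa[s]$,
  of size depending only on $\rho$ and~$c$,
  such that $\pm f\geq2|s|^{2k}$ on~$K_{\pm}$.
\end{lemma}

\begin{proof}
  We use the \L ojasiewicz inequality in the following form.
  Let $\varphi$ be a continuous definable function on the closed ball
  that is positive on a closed definable subset~$K$ of the punctured ball.
  Then $\varphi\geq\delta^2|s|^{2k}$ on~$K$
  for some $\delta\in\kappa^{\times}$ and some~$k$.
  For one~$\alpha$, this is \cite[Corollary~2.6.7]{BCR98},
  since $\kappa$ is cofinal in~$\kappa_{\alpha}$.
  By quantifier elimination, the inequality is an open condition on~$\alpha$.
  By compactness, finitely many pairs $(\delta_i,k_i)$ suffice,
  and we take $k=\max_ik_i$ and $\delta^{-1}=\sum_i(1+\delta_i^{-2})$.

  It is therefore enough to find $f$ with the \emph{right sign},
  meaning that $\pm f>0$ on~$K_{\pm}$, and to rescale it.
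  We do this on the zero set $V(I)$ of a radical ideal $I\subset\kappa[s]$,
  by induction on the dimension of $\kappa[s]/I$.
  There is nothing to do for the unit ideal,
  and the case $I=0$ is what we want.

  Apply Theorem~\ref{broecker} to the residue fields
  of the minimal primes of~$I$
  and to the sets of their orderings defined by~$K_+$.
  After clearing denominators by squares,
  we obtain a lattice function~$f_1$ of bounded size
  that has the right sign at these generic points.
  By compactness of the real spectrum in the constructible topology,
  there is a polynomial~$g$, in no minimal prime of~$I$,
  such that $f_1$ has the right sign on $V(I)\setminus\{g=0\}$.
  By induction, some $f_2$ of bounded size
  has the right sign on $V(I)\cap\{g=0\}$.

  Let $K$ be the closed subset of $(K_+\cup K_-)\cap V(I)$
  on which $f_2$ does not have the right sign.
  There $g^2|f_1|$ is positive,
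  so $g^2|f_1|\geq\delta^2|s|^{2k}(1+f_2^2)$ on~$K$
  for some $\delta$ and~$k$.
  Then $g^2f_1+\delta^2|s|^{2k}f_2$ has the right sign on~$V(I)$.
\end{proof}

\subsection{Going down}\label{ss:down}

The following is the bounded case of \cite[Proposition~8.5]{Aok24},
stated for an arbitrary site; see also \cite[Section~2.1]{Aok26}.

\begin{lemma}\label{going-down}
  Let $E\to E'$ be a map of sheaves on a site
  with values in the derived $\infty$-category of~$\ZZ$,
  both concentrated in nonnegative cohomological degrees.
  Suppose the following:
  \begin{enumerate}[label=(\roman*)]
    \item The map $H^0(E(Y))\to H^0(E'(Y))$ is bijective for every~$Y$.
    \item Every class of positive degree in $E(Y)$ or $E'(Y)$
      vanishes on a cover of~$Y$.
  \end{enumerate}
  Then $E\to E'$ is an equivalence.
\end{lemma}

\begin{proof}
  The map is an isomorphism on cohomology sheaves,
  and both sides are cohomologically bounded below.
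\end{proof}

\section{Proof}\label{s:proof}

Section~\ref{ss:transfer} relates orderings to real points.
We prove Theorems~\ref{entire} and~\ref{cover} in Section~\ref{ss:induction}
and Theorem~\ref{coh} in Section~\ref{ss:coh}.

\subsection{Transfer}\label{ss:transfer}

Let $P\subset A$ be the set of functions that are nonnegative on~$\RR^m$.
For a closed prime~$\pp$,
we write $\Ord(\pp)$ for $\Ord(\kappa(\pp),P)$.

\begin{proposition}\label{points}
  Let $\alpha\in\Ord(\pp)$,
  and let $g_1,\dots,g_r\in A$ be positive at~$\alpha$.
  Then they are simultaneously positive
  at some point of $Z(\pp)\cap\RR^m$.
\end{proposition}

We first record the consequence that we need.
Its proof uses the proposition only for the same prime.

\begin{corollary}\label{transfer}
  A sentence of ordered rings with parameters in $\kappa(\pp)$
  holds in $\kappa(\pp)_{\alpha}$ for every $\alpha\in\Ord(\pp)$
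  if and only if it holds generically.
\end{corollary}

\begin{proof}
  By quantifier elimination, its truth depends only
  on the signs of finitely many elements of~$\kappa(\pp)$.
  Suppose that it fails at some~$\alpha$.
  Adding $u^2$ to the list in Proposition~\ref{points}
  shows that it fails at a point of each~$Z_u$.
  Conversely, suppose that it fails somewhere on each~$Z_u$.
  An ultrafilter containing all these failure sets
  defines an ordering in $\Ord(\pp)$ at which it fails.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{points}]
  We argue by induction on $d=\dim\pp$.
  The prime~$\pp$ is invariant because $\kappa(\pp)$ has an ordering.
  By Lemma~\ref{tube}, there is a horn $\{|\bff|<|u|\}$
  on which each $g_i$ has the same sign as $g_i\circ\pi$.
  The function $g_0=u^2-|\bff|^2$ is positive at~$\alpha$.
  So it suffices to find a point of~$\RR^m$
  at which $g_0,\dots,g_r$ are all positive.
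  Assume that there is none.

  Let $\mathfrak d$ be the set of $a\in A$
  for which some $b\in A$ satisfies $|a|\leq bg_i$ at~$\alpha$ for all~$i$.
  It is an ideal containing $\pp$ and $g_0\dotsm g_r$.
  Choose a tuple~$\ba$ in~$\mathfrak d$ with $e=\dim\ba$ minimal.
  We may include $g_0\dotsm g_r$ and equations of~$Z(\pp)$ in~$\ba$,
  so $e<d$.
  Choose $b\in A$, positive on~$\RR^m$, such that the functions
  \[
    g_i'=bg_i-|\ba|^2
  \]
  are all positive at~$\alpha$.

  Suppose first that $e=-1$.
  Then $\min_ig_i'<0$ on all of~$\RR^m$.
  Hence $-\sum_ig_i'e^{-wg_i'}$ lies in~$P$ for large~$w$.
  It is negative at~$\alpha$, which is a contradiction.

  Suppose next that $e\geq0$.
  Let $\qq$ be a top prime of~$\ba$ and $R$ the completion of~$A_{\qq}$.
  We claim that there is no point~$\beta$ of the real spectrum of~$R$
  at which $P$ and the $g_i'$ are nonnegative and $|\ba|^2\neq0$.
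  If $\qq$ is not invariant, then $-1$ is a square in~$R$,
  and the claim is clear.
  Otherwise, identify $R$ with $\kappa(\qq)[[s]]$ by the Taylor map,
  and suppose that $\beta$ exists.
  An element of $P\setminus\qq$ is its constant term times a square,
  so $\beta$ induces an ordering $\beta_0\in\Ord(\qq)$.
  For $f\in(s)$ and $\delta\in\kappa(\qq)^{\times}$,
  the elements $\delta^2\pm f$ are squares.
  Thus $(s)$ is infinitesimal over~$\kappa(\qq)$ at~$\beta$.
  It follows that, at~$\beta$,
  every $f\in(s)^{k+1}$ satisfies $|f|\leq|s|^k$,
  and that $|\ba|\geq|s|^l>0$ for some~$l$.

  Put $k=2l+2$.
  By our assumption and Lemma~\ref{tube}\,(3), the sentence
  \[
    \text{for all sufficiently small $s$, some $i$ satisfies }
    T_kg_i\leq|s|^k
  \]
  holds generically on~$Z(\qq)$.
  By the inductive hypothesis and Corollary~\ref{transfer},
  it holds in $\kappa(\qq)_{\beta_0}$,
  and hence in every real closed extension.
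  So some $i$ satisfies $g_i\leq2|s|^k$ at~$\beta$.
  Then $bg_i<|s|^{2l}\leq|\ba|^2$ at~$\beta$, which proves the claim.

  We now enumerate the top primes as $\qq_1,\qq_2,\dots$.
  For $I\subset\{0,\dots,r\}$, put $g_I'=\prod_{i\in I}g_i'$.
  By the claim and the formal Positivstellensatz
  \cite[Proposition~4.4.1]{BCR98},
  for each~$j$ there are $n_j\geq1$ and an identity
  \[
    \sum_{\nu}a_{\nu}^{2n_j}+\sum_I\tau_Ig_I'=0
  \]
  in the completion of~$A_{\qq_j}$.
  Here each $\tau_I$ is a finite sum of elements of~$P$ times squares.
  Let $\mathfrak b_j$ be the ideal generated by the $a_{\nu}^{n_j}$.
  Choose $k_j$ with
  $\qq_j^{k_j}A_{\qq_j}\subset(\ba)\mathfrak b_j^2A_{\qq_j}$.
  Truncating the identity and clearing denominators,
  we find $u_j\notin\qq_j$ and $\sigma_{I,j}\in P$ such that
  \[
    u_j^2\sum_{\nu}a_{\nu}^{2n_j}+\sum_I\sigma_{I,j}g_I'
    \in\qq_j^{k_j}A_{\qq_j}.
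  \]

  Take the $v_j$ of Lemma~\ref{series}\,(2), and put
  \[
    b_{\nu}=\sum_j\epsilon_jv_ju_ja_{\nu}^{n_j},\qquad
    \sigma_I=\sum_j\epsilon_j^2v_j^2\sigma_{I,j}\in P,\qquad
    G=|\bb|^2+\sum_I\sigma_Ig_I',
  \]
  where $\bb=(b_{\nu})_{\nu}$.
  Then $G\in\qq_j^{k_j}A_{\qq_j}$ for every~$j$,
  and $(\bb)A_{\qq_j}=\mathfrak b_jA_{\qq_j}$ by Nakayama's lemma.
  By Lemma~\ref{series}\,(3), we can write
  \[
    u'G=\sum_{\mu,\nu}c_{\mu\nu}b_{\mu}b_{\nu}
  \]
  with $c_{\mu\nu}\in(\ba)$ and $u'$ outside every~$\qq_j$.

  The tuple~$\bb$ is not contained in~$\pp$,
  since $\pp\subsetneq\qq_1$
  and $(\bb)A_{\qq_1}$ contains a power of the maximal ideal.
  At~$\alpha$, we therefore have $G\geq|\bb|^2>0$,
  and so $|u'|\leq\sum_{\mu,\nu}|c_{\mu\nu}|$.
  This shows that $u'\in\mathfrak d$.
  But $\dim(\ba,u')<e$, contradicting the choice of~$\ba$.
\end{proof}

\subsection{The induction}\label{ss:induction}

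We consider the following statements,
each for all~$m$ and all finite abelian groups~$\Lambda$:
\begin{enumerate}
  \item[(a$_d$)]
    Let $\dim\ba<d$, $h\in(\ba)$, and $\xi\in H^q(\{h\neq0\};\Lambda)$.
    Then $W=\{|\ba|<|h|\}$ is covered
    by at most $N$ basic open subsets of $\{h\neq0\}$,
    each defined by at most $N$ elements of~$A$,
    on each of which $\xi$ is constant.
    Here $N$ depends only on $m$, $d$, and~$\Lambda$.
  \item[(b$_d$)]
    Theorem~\ref{entire} holds when $\dim Z\leq d$.
  \item[(c$_d$)]
    If $\dim\pp\leq d$ and $q>0$,
    then every class in $H^q(Z_u;\Lambda)$ vanishes generically.
\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{entire} and~\ref{cover}]
  Statements (b$_{-1}$) and (c$_{-1}$) are trivial.
  By Lemmas~\ref{step-a} and~\ref{step-bc} below,
  all three statements hold for every $d\geq0$.
  Theorem~\ref{entire} is~(b$_m$).
  For $h\neq0$, Theorem~\ref{cover} is~(a$_m$) with $\ba=(h/2)$.
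\end{proof}

\begin{lemma}\label{step-bc}
  Statements \textup{(a$_d$)} and \textup{(b$_{d-1}$)}
  imply \textup{(b$_d$)} and \textup{(c$_d$)}.
\end{lemma}

\begin{proof}
  Let $\dim\pp\leq d$ and $\xi\in H^q(Z_u;\Lambda)$.
  We first show that some $Z_{u_1}\subset Z_u$
  is covered by basic open sets as in~(a$_d$),
  with $\xi$ constant on their intersections with~$Z_{u_1}$.
  This is clear if $\pp$ is not invariant.
  Otherwise, choose a horn $\{|\bff|<|u_1|\}$
  on which $\pi$ is defined and takes values in~$Z_u$.
  Put $g=u_1^2-|\bff|^2$.
  Extend $\pi^*\xi$ from $\{g>0\}$ to $\{g\neq0\}$ by zero.
  Let $\ba$ consist of $g/2$ and equations of~$Z(\pp)$.
  Then $\dim\ba<d$ and $Z_{u_1}\subset\{|\ba|<|g|\}$,
  so (a$_d$) gives the required cover.

  Let $u_2$ be the product of~$u_1$
  and those defining functions of the cover that are not in~$\pp$.
  Each member of the cover meets $Z_{u_2}$ in an open and closed subset.
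  This proves~(c$_d$).

  For~(b$_d$), we may assume that $\dim Z=d$.
  Let $U$ be the given subset,
  and let $\pp_1,\pp_2,\dots$ be the top primes of equations of~$Z$.
  If $h\notin\pp_j$, apply the first paragraph
  to the characteristic function of~$U$, with $\Lambda=\ZZ/2$.
  We obtain $u_j\notin\pp_j$ and a lattice function~$f_j$
  with entries $G_{ab,j}\in A$, of a size independent of~$j$,
  such that $U$ agrees with $\{f_j>0\}$
  on the real points of~$Z(\pp_j)$ where $u_j\neq0$.
  If $h\in\pp_j$, take $u_j=1$ and $G_{ab,j}=-1$.

  With $v_j$ as in Lemma~\ref{series}\,(2),
  let $f$ be the lattice function
  with entries $\sum_j\epsilon_jv_j^2G_{ab,j}$,
  and put $u=\sum_j\epsilon_jv_ju_j$.
  Let $Z'$ be the union of $Z\cap\{u=0\}$
  and the components of~$Z$ of dimension less than~$d$.
  Then $\dim Z'<d$,
  and $U$ agrees with $\{f>0\}$ on the real points of $Z\setminus Z'$.
  The real parts of $Z$ and~$Z'$ are each cut out by one element of~$A$,
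  and (b$_{d-1}$) applies to $U\cap Z'$.
\end{proof}

The uniformity in~(b$_e$) is what allows us to use Br\"ocker's theorem:

\begin{lemma}\label{width}
  Assume \textup{(b$_e$)}.
  For every closed prime $\qq\subset A_m$ of dimension~$e$,
  the width of $(\kappa(\qq),P)$
  is at most the bound~$N$ given by \textup{(b$_e$)} for $\CC^{m+1}$.
\end{lemma}

\begin{proof}
  Let $\alpha\in\Ord(\qq)$,
  and consider a valuation with value group~$\Gamma$
  whose ring is convex for~$\alpha$.
  Let $g_1,\dots,g_r\in A$ be positive at~$\alpha$
  with linearly independent values in $\Gamma/2\Gamma$.
  We must show that $r\leq N$.

  Extend the valuation to a convex one on $\kappa(\qq)_{\alpha}$.
  The products $\sqrt{g_I}=\prod_{i\in I}\sqrt{g_i}$
  have distinct values modulo~$\Gamma$.
  So a sum $\sum_Ic_I\sqrt{g_I}$ with $c_I\in\kappa(\qq)$ not all zero
  has a unique dominant term.
  After the substitution $\sqrt{g_i}\mapsto\sigma_i\sqrt{g_i}$,
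  its sign is, up to a constant, a character of $\sigma\in\{\pm1\}^r$.
  In particular, the monic polynomial
  \[
    \mu(t)=\prod_{\sigma}\Bigl(t-\sum_i\sigma_i\sqrt{g_i}\Bigr)\in A[t]
  \]
  has discriminant $\delta\notin\qq$.

  Consider the $e$-dimensional analytic set
  $\{\mu=0\}\subset Z(\qq)\times\CC$.
  Among its real points with $g_1\dotsm g_r\delta\neq0$,
  those with all $g_i>0$ and $t=\sum_i\sqrt{g_i}$
  form an open and closed subset.
  By~(b$_e$), this subset is described by $f_1,\dots,f_N\in A_{m+1}$.
  By Weierstrass division by~$\mu$, we may take these in $A[t]$.

  Thus the following holds generically on~$Z(\qq)$:
  if all $g_i$ are positive,
  then the signs of $f_1,\dots,f_N$ at the root $\sum_i\sqrt{g_i}$
  distinguish it from every other root of~$\mu$.
  By Corollary~\ref{transfer}, the same holds at~$\alpha$.
  Hence at most $N$ characters of $\{\pm1\}^r$ have trivial common kernel,
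  and so $r\leq N$.
\end{proof}

In the next two proofs, we use the following standard fact.
A semialgebraic set of dimension at most~$c$
is covered by $c+1$ open semialgebraic subsets,
each a finite disjoint union of contractible open semialgebraic sets,
and this cover has a closed semialgebraic shrinking.
To see this, present the set as a union of open simplices of a complex.
For the $i$th subset, take the traces of the open stars,
in the barycentric subdivision,
of the barycenters of its $i$-simplices.
The same construction, with infinitely many stars,
applies to any open subset of~$\RR^c$.

\begin{lemma}\label{local}
  Assume \textup{(b$_e$)} and \textup{(c$_e$)}.
  Let $\ba$, $h$, $\xi$, and~$W$ be as in \textup{(a$_{e+1}$)},
  with $h\neq0$,
  and let $\qq$ be a top prime of~$\ba$ of dimension~$e$.
  There are $k\geq1$ and lattice functions $f_{i,\lambda}$
  with entries in~$A_{\qq}$,
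  indexed by $0\leq i\leq m$ and $\lambda\in H^q(*;\Lambda)$
  and of a size depending only on $m$ and~$e$,
  with the following property.
  If lattice functions $f'_{i,\lambda}$
  have the same entries modulo $\qq^kA_{\qq}$,
  then there is a horn~$H$ at~$\qq$ such that the sets
  \[
    W\cap H\cap\{f'_{i,\lambda}>0\}
  \]
  cover $W\cap H$, and $\xi$ restricts to~$\lambda$ on each of them.
\end{lemma}

\begin{proof}
  We may assume that $\qq$ is invariant,
  as otherwise there is an empty horn.
  We use the notation of Section~\ref{ss:horns} for~$\qq$.
  Since $h\in\qq$, Lemma~\ref{tube}\,(4) gives~$l$ such that
  $|h|>|F|^l>0$ on~$W$ near~$\qq$.
  Put $p=T_{l+1}h$.
  Choose~$u$ such that, on the tube defined by~$u$,
  the map $\Phi$ is defined, $|s|<1/3$,
  and $|h\circ\Phi-p|\leq|s|^{l+1}$.
  Consider
  \[
    K=\bigl\{(y,s)\in Z_u\times\RR^c\bigm|
    0<|s|\leq u(y)^2/2,\ |p(y,s)|\geq2|s|^{l+1}\bigr\}.
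  \]
  Then $\Phi$ maps $K$ into $\{h\neq0\}$,
  and $\Psi$ maps $W$ into~$K$ near~$\qq$.
  Both facts persist if we restrict $K$ to a smaller base~$Z_{u'}$,
  which we do freely.

  Let $\theta$ be the map from the base to a Euclidean space
  given by $u$ and the coefficients of~$p$.
  Then $K$ is the pullback along~$\theta$ of a semialgebraic family.
  By Hardt's theorem \cite[Theorem~9.3.2]{BCR98},
  the Euclidean space has a finite semialgebraic partition into sets~$B$
  over which the family is semialgebraically trivial,
  with fibers~$Y_B$.
  After shrinking the base,
  each polynomial used to describe the sets~$B$
  pulls back to a function that vanishes identically or nowhere.
  Then each $\theta^{-1}(B)$ is open and closed,
  and $K$ is the disjoint union of the spaces $\theta^{-1}(B)\times Y_B$.

  Cover each $Y_B$ by open sets $Y_{B,0},\dots,Y_{B,m}$ as above,
  allowing empty ones, with closed shrinking $Y'_{B,0},\dots,Y'_{B,m}$.
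  Let $V$ be one of the finitely many contractible pieces of some $Y_{B,i}$.
  The restriction of $\Phi^*\xi$ to $\theta^{-1}(B)\times V$
  comes from a class $\xi_{B,V}$ on $\theta^{-1}(B)$.
  If $q>0$, we use~(c$_e$) to shrink the base until all $\xi_{B,V}$ vanish,
  and we put $U_{B,V,0}=\theta^{-1}(B)$.
  If $q=0$, we let $U_{B,V,\lambda}$ be the set where $\xi_{B,V}=\lambda$.
  By~(b$_e$), it is described by finitely many elements of~$A$.
  In both cases, put
  \[
    O_{i,\lambda}=\bigcup_{B,V}U_{B,V,\lambda}\times V,\qquad
    C_{i,\lambda}=\bigcup_{B,V}U_{B,V,\lambda}\times(V\cap Y'_{B,i}),
  \]
  where $V$ runs over the pieces of~$Y_{B,i}$.
  The class $\Phi^*\xi$ restricts to~$\lambda$ on $O_{i,\lambda}$,
  and the sets $C_{i,\lambda}$ cover~$K$.

  The sets $C_{i,\lambda}$ and $K\setminus O_{i,\lambda}$
  are generically given by formulas with parameters in~$\kappa(\qq)$.
  Their fibers are disjoint and closed in the punctured unit ball.
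  By Corollary~\ref{transfer},
  the same holds at every ordering in $\Ord(\qq)$.
  We apply Lemmas~\ref{width} and~\ref{separate},
  and then Corollary~\ref{transfer} in the other direction.
  After shrinking the base,
  we obtain an integer~$k_0$ and lattice functions $\varphi_{i,\lambda}$
  of bounded size, with entries in $\kappa(\qq)[s]$, such that
  \[
    \varphi_{i,\lambda}\geq2|s|^{2k_0}\text{ on }C_{i,\lambda},\qquad
    \varphi_{i,\lambda}\leq-2|s|^{2k_0}\text{ on }K\setminus O_{i,\lambda}.
  \]

  Take $k$ larger than $2k_0$ and the degrees of all these entries.
  Define $f_{i,\lambda}$ by lifting the entries along~$T_{k-1}$.
  For any $f'_{i,\lambda}$ as in the statement,
  Lemma~\ref{tube}\,(3) gives
  \[
    |f'_{i,\lambda}-\varphi_{i,\lambda}\circ\Psi|\leq|F|^{2k_0}
  \]
  near~$\qq$.
  So on~$W$ near~$\qq$, some $f'_{i,\lambda}$ is positive at each point,
  and $\Psi$ maps $\{f'_{i,\lambda}>0\}$ into $O_{i,\lambda}$.
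  Since $\Phi\circ\Psi$ is the identity, the lemma follows.
\end{proof}

\begin{lemma}\label{step-a}
  Statements \textup{(b$_{d-1}$)} and \textup{(c$_{d-1}$)}
  imply \textup{(a$_d$)}.
\end{lemma}

\begin{proof}
  We may assume that $h\neq0$, and we argue by induction on $e=\dim\ba$.

  If $e=-1$, the closure of~$W$ lies in $\{h\neq0\}$.
  Cover $\{h\neq0\}$ by $m+1$ disjoint unions of contractible open sets,
  and split each according to the value of~$\xi$.
  This gives at most $(m+1)|\Lambda|$ open sets on which $\xi$ is constant.
  Shrink them to a closed cover of the closure of~$W$.
  For each of them, choose an element of~$A$
  that is positive on the closed set and negative outside the open set.
  The loci where these functions are positive form the required cover.

  Let $e\geq0$, and let $\qq_1,\qq_2,\dots$ be the top primes of~$\ba$.
  Lemma~\ref{local} gives integers~$k_j$
  and lattice functions $f_{i,\lambda,j}$ of a size independent of~$j$.
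  Let $z_j\notin\qq_j$ be a common denominator of their entries,
  and take the $v_j$ of Lemma~\ref{series}\,(2).
  Define lattice functions $f_{i,\lambda}$ with entries in~$A$
  by summing the entries of
  $\epsilon_jv_j^2z_j^2f_{i,\lambda,j}$ over~$j$.
  After division by $\epsilon_jv_j^2z_j^2$,
  their entries agree with those of $f_{i,\lambda,j}$
  modulo $\qq_j^{k_j}A_{\qq_j}$.
  So there are horns~$H_j$ at~$\qq_j$
  on which the conclusion of Lemma~\ref{local} holds
  for the same functions~$f_{i,\lambda}$.

  We may shrink $H_j$ into the horn
  $\{\sum_{j'\neq j}\epsilon_{j'}v_{j'}^2<\epsilon_jv_j^2\}$,
  so that the $H_j$ are pairwise disjoint.
  By Lemma~\ref{cofinal},
  $H_j$ contains a horn $\{|\ba|<|u_j|\}$.
  Put
  \[
    u=\sum_j\epsilon'_jv_je^{-v_j^2}u_j,
  \]
  with positive constants $\epsilon'_j$ that ensure convergence
  and satisfy $\sum_j\epsilon'_j\leq1$.
  Then $u$ lies in no~$\qq_j$,
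  and $\{|\ba|<|u|\}$ is contained in $\bigcup_jH_j$.
  Hence the sets
  \[
    W\cap\{|\ba|<|u|\}\cap\{f_{i,\lambda}>0\}
  \]
  cover $W\cap\{|\ba|<|u|\}$.
  Each is a disjoint union of open sets on which $\xi$ restricts to~$\lambda$,
  so $\xi$ is constant on it.
  Each is also a union of boundedly many basic open sets
  defined by boundedly many elements of~$A$.

  On the rest of~$W$, we have $|u|\leq|\ba|<|h|$.
  So the rest is contained in $\{|\ba'|<|h|\}$,
  where $\ba'=(\ba,u)/\sqrt2$.
  Since $h\in(\ba')$ and $\dim\ba'<e$,
  the inductive hypothesis finishes the proof.
\end{proof}

\subsection{Cohomology}\label{ss:coh}

\begin{proof}[Proof of Theorem~\ref{coh}]
  We apply Lemma~\ref{going-down} on~$X_{\gl}$ to the map
  \[
    \Gamma(Y_{\gl};\Lambda)\to\Gamma(Y;\Lambda).
  \]
  The group $H^0(Y_{\gl};\Lambda)$ consists of the functions $Y\to\Lambda$
  that are constant on the members of some cover in~$X_{\gl}$.
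  Classes of positive degree on the left vanish on a cover,
  as they do on any site.
  Both conditions therefore follow from Lemma~\ref{trivial} below.
\end{proof}

\begin{lemma}\label{trivial}
  Let $Y\subset M$ be a finite union of basic open sets
  and $\xi\in H^q(Y;\Lambda)$.
  Then $Y$ is a finite union of basic open sets
  on each of which $\xi$ is constant.
\end{lemma}

\begin{proof}
  We may assume that $Y=\{g_1>0,\dots,g_r>0\}$.
  Put $h=g_1\dotsm g_r$,
  and extend $\xi$ by zero to $M\setminus\{h=0\}$.
  As in the proof of Theorem~\ref{main},
  we may assume that $M=S\cap\RR^m$
  for a closed complex submanifold $S\subset\CC^m$ stable under conjugation,
  and that $h\in A$.
  The ideal sheaf of~$S$ is locally generated by $m$ sections,
  so it is generated by a finite tuple~$\bff$ in~$A$~\cite{Kri69}.
  Hence the distance to~$M$ is at most $w|\bff|$ on~$\RR^m$.

  Let $\varrho$ be the nearest-point retraction
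  of a tubular neighborhood of~$M$,
  and put $g=h^2e^{-2w}-|\bff|^2$.
  For large~$w$, the set $\{g>0\}$ lies in this neighborhood,
  and $|h\circ\varrho-h|<|h|$ on it.
  So $\varrho$ retracts $\{g>0\}$ onto $M\setminus\{h=0\}$.
  Extend $\varrho^*\xi$ by zero to $\{g\neq0\}$,
  apply Theorem~\ref{cover},
  and intersect the resulting basic open sets with~$Y$.
\end{proof}

\begin{thebibliography}{GWPL76}

\bibitem[ABF16]{ABF16}
F.~Acquistapace, F.~Broglia, and J.~F. Fernando,
\emph{On globally defined semianalytic sets},
Math. Ann. \textbf{366} (2016), 613--654.

\bibitem[ABF22]{ABF22}
F.~Acquistapace, F.~Broglia, and J.~F. Fernando,
\emph{Topics in global real analytic geometry},
Springer Monogr. Math., Springer, 2022.

\bibitem[ABFR10]{ABFR10}
F.~Acquistapace, F.~Broglia, J.~F. Fernando, and J.~M. Ruiz,
\emph{On the finiteness of Pythagoras numbers of real meromorphic functions},
Bull. Soc. Math. France \textbf{138} (2010).

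\bibitem[ABS05]{ABS05}
F.~Acquistapace, F.~Broglia, and M.~Shiota,
\emph{The finiteness property and \L ojasiewicz inequality for global semianalytic sets},
Adv. Geom. \textbf{5} (2005).

\bibitem[ABR96]{ABR96}
C.~Andradas, L.~Br\"ocker, and J.~M. Ruiz,
\emph{Constructible sets in real geometry},
Ergeb. Math. Grenzgeb. (3) \textbf{33}, Springer, 1996.

\bibitem[AC96]{AC96}
C.~Andradas and A.~Castilla,
\emph{Connected components of global semianalytic subsets of 2-dimensional analytic manifolds},
J. Reine Angew. Math. \textbf{475} (1996).

\bibitem[Aok24]{Aok24}
K.~Aoki, \emph{$K$-theory of rings of continuous functions},
arXiv:2402.05257.

\bibitem[Aok26]{Aok26}
K.~Aoki, \emph{On motivic cohomology of commutative C*-algebras},
arXiv:2609.17621.

\bibitem[Ben26]{Ben26}
O.~Benoist, \emph{\'Etale cohomology of Stein algebras},
arXiv:2604.05625.

\bibitem[BCR98]{BCR98}
J.~Bochnak, M.~Coste, and M.-F. Roy,
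\emph{Real algebraic geometry},
Ergeb. Math. Grenzgeb. (3) \textbf{36}, Springer, 1998.

\bibitem[Br\"o76]{Bro76}
L.~Br\"ocker,
\emph{Characterization of fans and hereditarily pythagorean fields},
Math. Z. \textbf{151} (1976).

\bibitem[Br\"o84]{Bro84}
L.~Br\"ocker, \emph{Spaces of orderings and semialgebraic sets},
in: Quadratic and Hermitian forms, CMS Conf. Proc. \textbf{4}, 1984.

\bibitem[Del85]{Del85}
H.~Delfs, \emph{The homotopy axiom in semialgebraic cohomology},
J. Reine Angew. Math. \textbf{355} (1985).

\bibitem[GWPL76]{GWPL76}
C.~G. Gibson, K.~Wirthm\"uller, A.~A. du~Plessis, and E.~J.~N. Looijenga,
\emph{Topological stability of smooth mappings},
Lecture Notes in Math. \textbf{552}, Springer, 1976.

\bibitem[Gra58]{Gra58}
H.~Grauert,
\emph{On Levi's problem and the imbedding of real-analytic manifolds},
Ann. of Math. (2) \textbf{68} (1958).

\bibitem[GR79]{GR79}
H.~Grauert and R.~Remmert, \emph{Theory of Stein spaces},
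Grundlehren Math. Wiss. \textbf{236}, Springer, 1979.

\bibitem[Kri69]{Kri69}
B.~Kripke, \emph{Finitely generated coherent analytic sheaves},
Proc. Amer. Math. Soc. \textbf{21} (1969).

\bibitem[Rui88]{Rui88}
J.~M. Ruiz,
\emph{On the connected components of a global semianalytic set},
J. Reine Angew. Math. \textbf{392} (1988).

\bibitem[Rui90]{Rui90}
J.~M. Ruiz, \emph{On the topology of global semianalytic sets},
in: Real analytic and algebraic geometry,
Lecture Notes in Math. \textbf{1420}, Springer, 1990.

\bibitem[Sch76]{Sch76}
S.~Scheinberg, \emph{Uniform approximation by entire functions},
J. Analyse Math. \textbf{29} (1976).

\bibitem[Whi65]{Whi65}
H.~Whitney, \emph{Tangents to an analytic variety},
Ann. of Math. (2) \textbf{81} (1965).

\end{thebibliography}

\end{document}
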